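# Closed manifolds of Lusternik–Schnirelmann category two: beyond the fundamental group

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Category is normalized so that cat(point) = 0. Throughout, $M$ is a closed connected manifold of dimension $n\ge3$, not necessarily orientable, and $M^\circ$ is $M$ minus an open ball. We write $\pi=\pi_1M$ and $\Lambda=\mathbb Z\pi$. Unlabelled tensor products are over $\mathbb Z$.

### Previous results

Dranishnikov, Katz and Rudyak [DKR] proved that $\operatorname{cat}M=2$ forces $\pi$ to be free. To my knowledge this is still the best general structure theorem for such manifolds. They asked whether the stronger conclusion $\operatorname{cat}M^\circ=1$ holds.

The answer is yes for $n=3$ [GG], for orientable 4-manifolds by a theorem of Hillman [Hi], and for sufficiently highly connected PL manifolds by Singhof's covering theorem [Si]. It is no in general: Iwase [Iw] has counterexamples among sphere bundles, for instance in dimension $4p$ for each odd prime $p$.

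A related problem is Rudyak's conjecture that $\operatorname{cat}M\ge\operatorname{cat}N$ whenever there is a degree one map $M\to N$ ([Ru1], [CLOT, Open Problem 2.48]). Known cases include dimension at most 4 [Ru2], collapse maps of connected sums [DSa], normal maps in a stable range [DSc], and simply connected spin manifolds of dimension at most 8 [DK].

### New results

We use the stabilized category $\operatorname{Qcat}\le\operatorname{cat}$ of Scheerer, Stanley and Tanré [SST], recalled in §2.

**Theorem A.** *Suppose that $\operatorname{cat}M\le2$, or only that $\operatorname{Qcat}M\le 2$. Then:*

1. *$\operatorname{Qcat}M^\circ\le1$.*
2. *$\pi$ is free, and there are isomorphisms of $\Lambda$-modules*
$$H_i(\widetilde M;\mathbb Z)\cong\Lambda\otimes H_i(M;\mathbb Z),\qquad 2\le i\le n-2 .$$
3. *If $n\le5$, then $M^\circ$ is homotopy equivalent to a wedge of spheres and Moore spaces $S^2\cup_m e^3$. In particular $\operatorname{cat}M^\circ\le1$.*

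*Conversely, a closed 5-manifold satisfying (2) has category at most 2.*

This weakens the hypothesis of [DKR] and strengthens its conclusion. In dimension 5 the new conclusion is a complete characterization. It is not a consequence of freeness. For example, a homology $S^1\times S^4$ with $\pi=\mathbb Z$ and $\pi_2\neq0$ violates (2), so it has category at least 3.

Part (1) extends to all values of the category.

**Theorem B.** *For every $M$ we have $\operatorname{Qcat}M^\circ=\operatorname{Qcat}M-1$.*

The dimension bound in part (3) is sharp. Thus the question of [DKR] has a positive answer in dimension $n$ exactly when $n\le5$.

**Theorem C.** *For every $n\ge6$ there is a smooth closed $n$-manifold with $\pi=\mathbb Z$, $\operatorname{cat}M=2$ and $\operatorname{cat}M^\circ\ge2$.*

Finally, Theorem A applies to every degree one image of a manifold of category two. The corresponding inheritance statement fails for category three.

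**Theorem D.**

(a) *If $f:M\to N$ is a degree one map of closed connected oriented manifolds and $\operatorname{Qcat}M\le2$, then $\operatorname{Qcat}N\le2$.*

(b) *There is a degree one map $M\to N$ of smooth closed simply connected 27-manifolds with $\operatorname{cat}M=3$ and $\operatorname{Qcat}N=\operatorname{cat}N=4$. In particular, Rudyak's conjecture is false.*

Theorem B develops the duality argument of [DKR], using stable cohomotopy as in [Ru1] and twisted Euler classes as in [KW]. The formula in A(2) is modelled on the work of Iwase, Saito and Sumi on co-H-spaces [ISS]. Theorem C uses Iwase's idea of an obstruction killed by suspension. Surgery was applied to Rudyak's conjecture, in the positive direction, in [DSc].

## 2. The stabilized category

Let $(X,x_0)$ be a connected space of CW type. We use parametrized spectra over $X$, that is, local systems of spectra [MS]. Smash products are fibrewise, and $\mathbb S$ is the constant sphere spectrum. Put
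$$H_i(X;E)=\pi_i\operatorname{hocolim}_XE,\qquad H^i(X;E)=\pi_{-i}\operatorname{holim}_XE=[\mathbb S,\Sigma^iE].$$
For the Eilenberg–Mac Lane spectrum $HL$ of a local system $L$, these are the ordinary groups. We call $E$ *$m$-connective* if its fibres have no homotopy below degree $m$.

For $g:Z\to X$, let $\mathbb S[Z]$ be obtained by applying $\Sigma^\infty_+$ to the homotopy fibres of $g$. This construction preserves homotopy pushouts, and $H_*(X;E\wedge\mathbb S[Z])=H_*(Z;g^*E)$.

Put $R=\mathbb S[x_0]$, and define $J=J_X$ and $e=e_X$ by the cofibre sequence
$$R\longrightarrow\mathbb S\xrightarrow{\ e\ }J .$$
The fibre of $J$ is $\Sigma^\infty\Sigma\Omega X$, so $J$ is 1-connective. Write $J^k$ for its smash powers.

The Ganea fibration $G_k\to X$ is the fibrewise join of $k+1$ path fibrations. It has a section if and only if $\operatorname{cat}X\le k$. Also $G_1\simeq\Sigma\Omega X$, and $G_{k+1}$ is obtained up to homotopy by attaching a cone to $G_k$ [CLOT]. Unreduced suspension turns joins into smash products, so there are cofibre sequences
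$$\mathbb S[G_k]\longrightarrow\mathbb S\xrightarrow{\ e^{k+1}\ }J^{k+1}.\tag{2.1}$$
The inclusion $G_{k-1}\to G_k$ induces $1\wedge e:J^k\to J^{k+1}$.

We define $\operatorname{Qcat}X$ to be the least $k$ with $e^{k+1}=0$. Equivalently, it is the least $k$ for which $\mathbb S[G_k]\to\mathbb S$ has a right inverse. We use three standard facts.

**Naturality.** A map $f:X\to Y$ induces $J_X\to f^*J_Y$, carrying $e_X$ to $f^*e_Y$. Hence passing to a homotopy retract cannot increase Qcat.

**Products.** A class $\mathbb S\to E$ vanishing at $x_0$ factors through $e$. So a nonzero product of $k$ such classes forces $\operatorname{Qcat}X\ge k$.

**Poincaré duality** ([MS]; for topological manifolds see [Lu, §5.5.6]). For a manifold $U$ without boundary there is an equivalence of spectra, natural in $E$ and in open inclusions, inducing
$$H^i_c(U;E)\cong H_{-i}(U;E\wedge S^{-TU}).$$
Consequently, if $V$ is compact with $\partial V=\partial_0\sqcup\partial_1$, then
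$$H^i(V,\partial_0;E)\cong H_{-i}(V,\partial_1;E\wedge S^{-TV}).$$
For $E=HL$ this is ordinary Poincaré–Lefschetz duality.

## 3. Proof of Theorem B

**Lemma 3.1.** *Let $E$ be any parametrized spectrum over $M$ and let $u\in H^0(M;E)$. Then $ue=0$ in $H^0(M;E\wedge J)$ if and only if $u|_{M^\circ}=0$.*

*Proof.* The first condition says that $u$ comes from $H^0(M;E\wedge R)$. The second says that $u$ comes from $H^0(M,M^\circ;E)=H^0_c(D;E)$, where $D$ is the deleted ball.

Put $E'=E\wedge S^{-TM}$. Duality identifies the two maps into $H^0(M;E)$ with the inclusion-induced maps
$$H_0(x_0;E')\to H_0(M;E'),\qquad H_0(D;E')\to H_0(M;E').$$
These have the same image, since $D$ is contractible and $M$ is connected. ∎

Taking $u=1$ gives $\operatorname{Qcat}M\ge1$. Taking $u=e_M^k$ shows that $\operatorname{Qcat}M\le k$ if and only if $e_M^k|_{M^\circ}=0$. It remains to prove, for $k\ge1$, that
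$$e_M^k|_{M^\circ}=0\iff e_{M^\circ}^k=0 .$$
The implication from right to left is naturality.

Suppose $k\ge2$. The map $\Omega M^\circ\to\Omega M$ is $(n-2)$-connected, so $J_{M^\circ}\to J_M|_{M^\circ}$ has $n$-connective cofibre. The fibre of $J_{M^\circ}^k\to J_M^k|_{M^\circ}$ is therefore $(n+k-2)$-connective, and in particular $n$-connective. Since $H^i(M^\circ;L)=0$ for all $i\ge n$ and all $L$, the group $H^0$ with coefficients in this fibre vanishes. Thus $H^0(M^\circ;J_{M^\circ}^k)\to H^0(M^\circ;J_M^k)$ is injective, as required.

Suppose $k=1$ and $e_M|_{M^\circ}=0$. Then $\mathbb S[M^\circ]\to\mathbb S$ factors through $R$. Hence $H_*(M^\circ;L)\to H_*(M;L)$ factors through $H_*(x_0;L)$, naturally in $L$. Taking $L=\Lambda$ in degree zero splits the augmentation $\Lambda\to\mathbb Z$ over $\Lambda$, so $\pi=1$. Taking $L=\mathbb Z$ gives $H_i(M)=0$ for $0<i<n$. Thus $M^\circ$ is contractible and $e_{M^\circ}=0$. ∎

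## 4. Proof of Theorem A

Part (1) follows from Theorem B.

### The homology of the universal cover

**Lemma 4.1.** *If $\operatorname{Qcat}X\le1$, then $J$ is a retract of $R\wedge K$, where $K=\Sigma\Omega X$. Consequently $H_*(X,x_0;E)$ is a retract of $\pi_*(E_{x_0}\wedge K)$, naturally in $E$. If $X$ has finite homotopy type, $K$ can be replaced by a finite complex.*

*Proof.* Let $\sigma:\mathbb S\to\mathbb S[G_1]$ be a right inverse of the projection. The fibre $\Omega X*\Omega X$ of $G_1$ is connected, so $[R,\mathbb S[G_1]]\to[R,\mathbb S]=\mathbb Z$ is an isomorphism. Therefore $\sigma$ commutes up to homotopy with the canonical maps from $R$. Passing to cofibres makes $J$ a retract of $\mathbb S[G_1]/R$.

Over $X$, the space $G_1$ is the homotopy pushout of $PX\leftarrow PX\times_XPX\to PX$, where $PX$ is the contractible path space. Hence
$$\mathbb S[G_1]/R\simeq\operatorname{cofibre}(R\wedge\Omega X_+\to R)\simeq R\wedge\Sigma\Omega X.$$
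If $X$ is finite, then $J$ is a finite cell object. Its map to $R\wedge\Sigma\Omega X$ then factors through $R\wedge K$ for a finite subcomplex $K$. ∎

**Lemma 4.2.** *Let $\pi$ be a finitely generated free group and $A$ a finitely generated abelian group. Every direct summand $H$ of the $\Lambda$-module $\Lambda\otimes A$ is isomorphic to $\Lambda\otimes A'$ for some abelian group $A'$.*

*Proof.* By [Ba], finitely generated projective modules over $\mathbb Z\pi$ and over $\mathbb F_p\pi$ are free. The quotient of $H$ by its $\mathbb Z$-torsion is projective, so it is free and splits off. Passing to primary components, we may assume that $A=\bigoplus_k(\mathbb Z/p^k)^{m_k}$.

The standard surjection $\operatorname{End}(A)\to\prod_kM_{m_k}(\mathbb F_p)$ has nilpotent kernel. So does the surjection
$$\operatorname{End}_\Lambda(\Lambda\otimes A)=\Lambda^{\rm op}\otimes\operatorname{End}(A)\longrightarrow\prod_kM_{m_k}\big((\mathbb F_p\pi)^{\rm op}\big).$$
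In each factor on the right, an idempotent has free image and free kernel, so it is conjugate to a coordinate projection. Units lift modulo a nilpotent ideal, and idempotents congruent modulo such an ideal are conjugate. Hence the idempotent defining $H$ is conjugate to a coordinate projection of $\Lambda\otimes A$. ∎

*Proof of A(2).* Apply Lemma 4.1 to $X=M^\circ$ and $E=H\Lambda$. It shows that the $\Lambda$-module $H_i(X,x_0;\Lambda)$ is a summand of $\Lambda\otimes\widetilde H_i(K)$.

For $i=1$ this module is the augmentation ideal $I$ of $\Lambda$. Since $H_1(\Sigma\Omega X)$ is free abelian, $I$ is projective. Thus $\pi$ has cohomological dimension at most one, and it is free by Stallings' theorem [St].

For $i\ge2$, take $K$ finite. Lemma 4.2 gives $H_i(\widetilde X)\cong\Lambda\otimes A_i$. Since $\pi$ is free, the spectral sequence of the covering reduces to exact sequences
$$0\to H_0(\pi;H_i\widetilde X)\to H_i(X)\to H_1(\pi;H_{i-1}\widetilde X)\to0 .$$
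For $i\ge2$ the first term is $A_i$, and the last is zero by Shapiro's lemma. So $A_i\cong H_i(X)$. Finally, replacing $X$ by $M$ changes neither $H_i(X)$ nor $H_i(\widetilde X)$ for $i\le n-2$. ∎

### Dimensions at most five

**Proposition 4.3.** *Let $3\le n\le5$. Suppose that $\pi$ is free and $\pi_2(M^\circ)\cong\Lambda\otimes A$, with $A$ finitely generated. Then $X=M^\circ$ is homotopy equivalent to a wedge of spheres and the Moore space $M(A,2)$.*

*Proof.* We convert right modules to left modules by the orientation-twisted involution of $\Lambda$. Duality gives
$$H_{n-1}(\widetilde X)\cong H^1(M,x_0;\Lambda)\cong\operatorname{Hom}_\Lambda(I,\Lambda),$$
which is free. For $n=5$, since $\pi$ has no cohomology above degree one, we also have
$$H_3(\widetilde X)=H_3(\widetilde M)\cong H^2(M;\Lambda)\cong\operatorname{Hom}_\Lambda(\Lambda\otimes A,\Lambda).$$
This is free as well. So $H_3(\widetilde X)$ and $H_4(\widetilde X)$ are free in all cases, and the higher groups vanish.

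We claim that both modules consist of spherical classes. In degree three this follows from the Hurewicz theorem. Degree four matters only for $n=5$. Here we use Whitehead's natural exact sequence [Wh]
$$\pi_4(X)\to H_4(\widetilde X)\xrightarrow{\ b\ }\Gamma(\pi_2X),$$
where $\Gamma$ is the universal quadratic functor. Since $\pi_2X=\pi_2M$, the map $b$ factors through $H_4(\widetilde M)\cong H^1(\pi;\Lambda)$. If $t_1,\dots,t_r$ is a basis of $\pi$, this module has generators $s_1,\dots,s_r$ satisfying
$$\sum_i(\pm t_i^{-1}-1)s_i=0,$$
with signs given by the orientation character.

The group $\Gamma(\bigoplus_{g\in\pi}gA)$ is a sum of copies of $\Gamma(A)$ indexed by $\pi$ and copies of $A\otimes A$ indexed by the two-element subsets of $\pi$. Being torsion-free, $\pi$ acts freely on both index sets. So $\Gamma(\pi_2X)\cong\Lambda\otimes A''$ for some abelian group $A''$.

The map $\Lambda^r\to\Lambda$ given by $(\lambda_i)\mapsto\sum(\pm t_i^{-1}-1)\lambda_i$ is injective with cokernel $\mathbb Z$. Indeed, up to a ring automorphism it is the standard resolution for a free group. It splits over $\mathbb Z$, so it remains injective after tensoring with $A''$. Therefore every $\Lambda$-homomorphism $H_4(\widetilde M)\to\Lambda\otimes A''$ kills all the $s_i$. Thus $b=0$, proving the claim.

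Now map to $X$ the wedge of the following spaces: circles representing a basis of $\pi$, the space $M(A,2)$ realizing $1\otimes A\subset\pi_2X$, and spheres representing $\Lambda$-bases of $H_3(\widetilde X)$ and $H_4(\widetilde X)$. This map is an isomorphism on $\pi_1$ and on the homology of universal covers, so it is a homotopy equivalence. ∎

The proof of A(2) verifies the hypotheses of Proposition 4.3, which gives A(3). Conversely, if $n=5$ and (2) holds, the proposition shows that $M^\circ$ is a suspension up to homotopy. Attaching the last cell gives $\operatorname{cat}M\le2$. This proves Theorem A. ∎

## 5. Proof of Theorem C

Write $DT$ for the double of a compact manifold $T$. Both $DT$ and $(DT)^\circ$ retract onto $T$. Our examples are doubles of thickenings of a single 4-dimensional complex.

### Step 1. The complex

Let $P=S^2\cup_2e^3=\Sigma\mathbb{RP}^2$, with bottom cell $\iota$. Put
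$$\beta=[\iota,\iota]\in\pi_3P .$$
The group $\pi_3P=\Gamma(\mathbb Z/2)=\mathbb Z/4$ is generated by the Hopf map, and $\beta$ is twice the generator. So $\beta$ has order two. Being a Whitehead product, it satisfies $\Sigma\beta=0$.

In $P\vee P$ we have $2[\iota_1,\iota_2]=[2\iota_1,\iota_2]=0$. Hence the pinch map sends $\beta$ to $\beta_1+\beta_2$. In other words $\beta$ is a co-H-map, and
$$(f+g)\circ\beta=f\circ\beta+g\circ\beta\tag{5.1}$$
for pointed maps $f,g$ out of $P$. The cofibre of a co-H-map is a co-H-space [BH], so $C_\beta=P\cup_\beta e^4$ has category one.

Let $X_0=S^1\vee P$, let $t$ generate $\pi_1X_0$, and put
$$X=X_0\cup_{\beta+t\beta}e^4 .$$
The collapse $X_0\to P$ extends over $X$ because $2\beta=0$. So $\beta$ is nonzero in $\pi_3X$, where it satisfies $t\beta=\beta$.

This forces $\operatorname{cat}X\ge2$. Otherwise $X$ would be a pointed homotopy retract of $\Sigma\Omega X$, which is a wedge of circles and a simply connected space $Y$. After collapsing a tree, the universal cover of this wedge is $\bigvee_gY_g$, with summands freely permuted by a free group. A homotopy class of $\bigvee_gY_g$ is carried by a finite subwedge. If it is fixed by an element of infinite order, it is also carried by a disjoint finite subwedge, and so it is zero. This contradicts $t\beta=\beta\ne0$.

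### Step 2. A six-dimensional thickening

Let $Q=(S^2\times S^2)^\circ$. Then
$$\partial(Q\times D^2)=(S^3\times D^2)\cup(Q\times S^1).$$
The interior of $Q\times S^1$ is a spin 5-manifold. In it choose disjoint framed embedded 2-spheres representing $\iota_1-\iota_2$ and $2\iota_1$, and attach 3-handles along them. The resulting 6-manifold is homotopy equivalent to $P$. Its boundary still contains $S^3\times D^2$, whose core represents $[\iota_1,\iota_2]=\beta$.

Attach an orientable 1-handle away from $S^3\times D^2$. Join two parallel copies of $S^3$ by a tube along an arc in the boundary running once over this handle. This gives an embedded 3-sphere representing $\beta+t\beta$. Its normal 2-plane bundle is trivial, so we can attach a 4-handle along it.

After multiplying by $D^{n-6}$, we have a compact $n$-manifold $T\simeq X$ whose last handle corresponds to the 4-cell. Put $M=DT$. All handles of $T$ have index at most $n-2$, so $\partial T$ is connected and $\pi_1\partial T\to\pi_1T$ is onto. Thus $\pi_1M=\mathbb Z$. By Step 1, both $M$ and $M^\circ$ have category at least 2. It remains to prove $\operatorname{cat}M\le2$.

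### Step 3. Factoring the 4-cell through the cone on $\beta$

Let $i:P\to X_0$ and $j:P\to C_\beta$ be the inclusions, and let $\lambda=i+t\cdot i$. Put
$$Z=X_0\vee C_\beta,\qquad\gamma=\lambda+j:P\to Z,\qquad X'=Z\cup_\gamma CP .$$
By (5.1), $\lambda\beta=\beta+t\beta$. Also $\lambda\beta\simeq\gamma\beta$ in $Z$, by a homotopy passing once over the 4-cell of $C_\beta$.

Define $\varphi:X\to X'$ to be the inclusion on $X_0$, this homotopy on an outer annulus of the 4-cell, and the cone on $\beta$ on the inner disc $D^4=CS^3$.

Define $\rho:X'\to X$ as follows. It is the identity on $X_0$. On $C_\beta$ it extends $-\lambda$, passing once over the 4-cell of $X$; this is possible by (5.1). On $CP$ it is a null-homotopy of $\lambda-\lambda$ inside $X_0$.

The composite $\rho\varphi$ is the identity on $X_0$, and it multiplies $H_4(\widetilde X,\widetilde X_0)=\mathbb Z[t^{\pm1}]$ by a unit. So it is a homotopy equivalence.

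Since $\operatorname{cat}Z=1$, the evaluation $\Sigma\Omega Z\to Z$ has a homotopy section $s$. Then $X'$ is a homotopy retract of $\Sigma\Omega Z\cup_{s\gamma}CP$. Replace $X'$ by this space, use $T\simeq X$, and correct $\rho$ by a homotopy equivalence. We obtain the following data:

* a space $X'=Z\cup_\gamma CP$, where now $Z=\Sigma Z_0$ is a suspension;
* maps $\varphi:T\to X'$ and $\rho:X'\to T$ with $\rho\varphi\simeq1$;
* a subset $\Delta=D^4\times D^{n-4}$ of the last handle, meeting $\partial T$ in $D^4\times S^{n-5}$, such that $\varphi(T\setminus\Delta)\subset Z$ and $\varphi|_\Delta$ is projection to $D^4$ followed by the cone on $\beta$.

### Step 4. The category of the double

Turn $\partial T\to T$ into a fibration and pull it back along $\rho$. Call the result $B\to X'$, with fibre $F$. Form the double mapping cylinder
$$E=X'_-\cup(B\times[0,1])\cup X'_+ .$$
The homotopy $\rho\varphi\simeq1$ lifts $\varphi|_{\partial T}$ to $B$. This gives a map
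$$\Phi:M=T_-\cup(\partial T\times[0,1])\cup T_+\longrightarrow E .$$
The maps $\rho$ and $B\to\partial T$ induce a map $E\to M$. Its composite with $\Phi$ is an equivalence on each of the three terms of the homotopy pushout. So $\Phi$ has a left homotopy inverse.

Let $E'=E|_Z\cup X'_-$. Trivializing $B$ over the cone $CZ_0$ shows that $E|_Z$ is obtained, up to homotopy, from $Z_-\vee\Sigma F$ by attaching $CZ_0\times CF$ along $Z_0*F$. To obtain $E'$ we also attach $CP$ to $Z_-$. Thus $E'$ is a suspension with cones attached to it, and $\operatorname{cat}E'\le2$. It suffices to deform $\Phi$ into $E'$.

The map $\Phi$ already lands in $E'$ outside the interior of the $n$-ball
$$U=D^4\times\big((S^{n-5}\times[0,1])\cup D^{n-4}_+\big).$$
Choose a fibre homotopy trivialization of the pullback of $B$ to $CP$. The $F$-coordinate of our lift is then a map $D^4\times S^{n-5}\to F$. It is homotopic to the projection followed by some $h:S^{n-5}\to F$. Consequently $\Phi:(U,\partial U)\to(E,E')$ factors, up to homotopy of pairs, through a map
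$$(U,\partial U)\to(CP\times CF,\ P*F)$$
whose boundary is the join $\beta*h$.

Now $\beta*h\simeq(\Sigma\beta)\wedge h$ is null-homotopic, and $CP\times CF$ is contractible. Hence $\Phi|_U$ deforms into $E'$ relative to $\partial U$. So $E'$ dominates $M$, and $\operatorname{cat}M\le2$. ∎

## 6. Proof of Theorem D(a)

By the Hopf–Epstein theorem [Ep], we may homotope $f$ so that the preimage of some ball is a single ball, mapped homeomorphically. Delete two smaller open balls and their preimages. This gives a degree one map
$$f:(V;\partial_0,\partial_1)\to(V';\partial_0',\partial_1').$$
For coefficients defined on $M$, excision identifies the homology and cohomology of each pair $(V,\partial_j)$ with those of $(M^\circ,\mathrm{pt})$. The same holds for $N$.

By Theorem B, $\operatorname{Qcat}M^\circ\le1$. For a parametrized spectrum $E$ over $N$, define
$$\tau:H_*(V,\partial_1;f^*E\wedge S^{-TM})\to H_*(V,\partial_1;f^*E\wedge S^{-n})$$
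in three steps. Apply the natural inclusion of Lemma 4.1. Use the orientation to identify the fibre of $S^{-TM}$ at the base point with $S^{-n}$. Then apply the natural retraction of Lemma 4.1.

Writing PD for duality on $V$, we obtain
$$f_*\circ\tau\circ\mathrm{PD}\circ f^*:\ H^i(V',\partial_0';E)\to H_{n-i}(V',\partial_1';E).\tag{6.1}$$
This is induced by a map of spectra natural in $E$.

Suppose $E=HL$. The orientation gives a global equivalence $f^*HL\wedge S^{-TM}\simeq f^*HL\wedge S^{-n}$ extending the identification at the base point. By naturality in Lemma 4.1, $\tau$ is induced by this equivalence. So (6.1) is, up to sign, the map
$$u\mapsto f_*([V]\cap f^*u)=[V']\cap u,$$
which is an isomorphism.

In each degree, both sides of (6.1) depend on only finitely many Postnikov layers of $E$. By the five lemma, (6.1) is an isomorphism for every $E$. In particular,
$$f^*:H^0(N^\circ,\mathrm{pt};E)\to H^0(M^\circ,\mathrm{pt};f^*E)$$
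is injective.

Take $E=J_N^2$. It is 2-connective, so the base points may be omitted. The class $f^*(e_N^2|_{N^\circ})$ is an image of $e_{M^\circ}^2=0$. Hence $e_N^2|_{N^\circ}=0$, and Lemma 3.1 gives $e_N^3=0$. ∎

## 7. Proof of Theorem D(b)

We construct a complex whose obstruction $e^3$ is nonzero, but dies after twisting by a non-spin bundle at no cost in category. Surgery and doubling then give the manifolds. We write $\eta$ for the Hopf map $S^4\to S^3$ and for its stable class. Recall that stably $2\eta=0$ and $\eta^3\ne0$.

### Step 1. The complex

Let $Y=S^4\times S^4\times S^4$, with 4-skeleton $Y_1$ and 8-skeleton $Y_2$. Let $W=S^3\vee S^3\vee S^3$. Glue along $\eta\vee\eta\vee\eta:Y_1\to W$ to form
$$X=W\cup_{Y_1}Y.$$
Its cells have dimensions $0,3,8,12$, so $\operatorname{cat}X\le3$.

Define $u_i:X\to S^3$ to be the $i$th projection on $W$ and $\eta\circ\mathrm{pr}_i$ on $Y$. The stable cohomotopy product $u_1u_2u_3$ pulls back to the composite
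$$Y\to S^{12}\xrightarrow{\eta^3}S^9.$$
This is nonzero, because the top cell of $Y$ splits off stably. Hence $\operatorname{Qcat}X=3$.

**Lemma 7.1.** *There is $z\in H^0(X;\Sigma J^2)$ with $e^3=(1\wedge e)\circ(\eta z)$.*

*Proof.* Let $J_0$ be the fibre of $J$ at the base point. Let $I_*$ be the augmentation ideal of the Pontryagin ring $\pi_*\Sigma^\infty_+\Omega X$. Then $\pi_{*+1}J_0=I_*$, with the ring acting by multiplication. For $x,y\in I_*$, write $[x|y]\in\pi_{|x|+|y|+2}(J_0^2)$ for their smash product.

Let $a_i\in I_2$ be adjoint to the $i$th sphere of $W$. Let $b_i\in I_3$ be adjoint to the $i$th map $S^4\to Y\to X$. Since $\eta:S^4\to S^3$ is a suspension, $b_i=\eta a_i$. Distinct $b_i$ commute in the graded sense, because they come from different factors of $\Omega Y$. Thus
$$\eta^2(a_ia_j+a_ja_i)=0\qquad(i\ne j).\tag{7.1}$$
The reduced diagonal of a sphere is null-homotopic, so each $b_i$ is primitive. It therefore acts on the products $[x|y]$ as a graded derivation. Signs are irrelevant for multiples of $\eta$.

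Let $E$ be a parametrized spectrum over $Y$ with fibre $E_0$. The connecting homomorphism
$$\bigoplus_{i<j}\pi_8E_0=H^0(Y_2,Y_1;E)\longrightarrow H^1(Y,Y_2;E)=\pi_{11}E_0$$
is given by
$$(z_{ij})\longmapsto\pm b_1z_{23}\pm b_2z_{13}\pm b_3z_{12}.\tag{7.2}$$
Indeed, the cell structure of $S^4$ presents $\mathbb S$ over $S^4$ as the cofibre of the map $\Sigma^3R\to R$ given by the fundamental loop class. The cell structure of $Y$ gives the external smash product of three such presentations, and (7.2) is its Koszul differential.

Take $E$ to be the pullback of $\Sigma J^2$, and put
$$z_{ij}=\eta\big([a_i|a_j]+[a_j|a_i]\big)\in\pi_7J_0^2=\pi_8E_0 .$$
The image of $(z_{ij})$ under (7.2) is
$$\eta^2\sum_{(i,j,k)}\big([a_ka_i|a_j]+[a_i|a_ka_j]\big),$$
summed over the permutations of $(1,2,3)$. Group the first terms by $j$ and the second terms by $i$. By (7.1) the sum is zero. So $(z_{ij})$ extends to a class
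$$z\in H^0(Y,Y_1;E)=H^0(X,W;\Sigma J^2).$$

We now compare $\eta z$ with $e^2$. Since $J^2$ is 6-connective, passing to groups relative to $W$ or $Y_1$ does not change $H^0(-;J^2)$.

The spectrum $J_Y$ is 4-connective. The leading term of $e_Y$ is $\pm\sum y_i\otimes b_i\in H^4(Y;\pi_4J_Y)$, where the $y_i$ are the standard generators and the $b_i$ are regarded as classes of $\Omega Y$. On the 8-dimensional complex $Y_2$, the class $e_Y^2$ is determined by the ordinary cup square of this term. Its value on the $ij$ cell is thus $\pm[b_i|b_j]\pm[b_j|b_i]$. By naturality, the value of $e_X^2$ on that cell is
$$\eta^2\big([a_i|a_j]+[a_j|a_i]\big)=\eta z_{ij}.$$

Hence $e^2-\eta z$ vanishes on the 8-skeleton of $X$, and so on the complement of a point in the 12-cell. The class $e$ vanishes on the open 12-cell. These two open sets cover $X$, so the product $(e^2-\eta z)e$ is zero. ∎

### Step 2. A twisted section

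Using the Ganea spaces of $X$, form the homotopy pushout
$$Z=G_2\cup_{G_1}(G_1\times S^2).$$
It is simply connected and of finite type. Up to homotopy it is obtained by attaching cones to the suspension $G_1\vee S^2$. Hence $\operatorname{cat}Z\le2$.

There are natural maps $Z\to X$ and $Z\to S^2$. Let $\xi$ be the pullback to $Z$ of the Hopf complex line bundle on $S^2$, normalized to virtual rank zero. Over $S^2$, this virtual bundle has Thom spectrum $C\eta=\mathbb S\cup_\eta e^2$. The fibrewise Thom spectrum of $\xi$ over $X$ is therefore
$$\Theta=\mathbb S[G_2]\cup_{\mathbb S[G_1]}\big(\mathbb S[G_1]\wedge C\eta\big).$$
It maps to the constant spectrum $C\eta$. By (2.1), the cofibre of this map is
$$\mathcal C=J^3\cup_{J^2}(J^2\wedge C\eta).$$

The composite $\mathbb S\to C\eta\to\mathcal C$ is the image of $e^3$. By Lemma 7.1, it is also the image of $\eta z$ under $J^2\to J^2\wedge C\eta\to\mathcal C$. The first of these maps kills multiples of $\eta$, so the composite is zero.

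Hence the unit $\mathbb S\to C\eta$ lifts to a class $\sigma\in H^0(X;\Theta)$. The Thom class $\Theta\to C\eta\to H\mathbb Z$ sends $\sigma$ to $1\in H^0(X;\mathbb Z)$.

### Step 3. Surgery

Embed a 12-dimensional simplicial model of $X$ in $\mathbb R^{27}$, and let $T\simeq X$ be a smooth regular neighbourhood. By general position, $(T,\partial T)$ is 14-connected. Replace $Z\to X\simeq T$ by a fibration, and let $Z_\partial$ be its restriction to $\partial T$. Then $Z_\partial\to Z$ is 14-connected.

Since $T$ is parallelized, duality gives
$$H^0(T;\Theta)\cong H_{27}(T,\partial T;\Theta)=\pi_{27}\big(Z^\xi/Z_\partial^\xi\big).$$
By Pontryagin–Thom, $\sigma$ is represented by a smooth compact 27-manifold $T'$ with a map
$$(T',\partial T')\to(Z,Z_\partial)$$
and an identification of its stable normal bundle with the pullback of $\xi$. The Thom class sends $\sigma$ to $1$, which is dual to $[T,\partial T]$. So the composite $(T',\partial T')\to(T,\partial T)$ has degree one.

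Surgery below the middle dimension makes such a map from an $m$-manifold to a space of finite type $\lfloor m/2\rfloor$-connected, without changing its bordism class [Wa, Chapter 1]. Apply it first to the boundary, attaching the traces to $T'$, and then to the interior. We may thus assume that $\partial T'\to Z_\partial$ and $T'\to Z$ are both 13-connected.

Now $T'$ is simply connected and $(T',\partial T')$ is 12-connected. By duality, $H^j(T';A)=0$ for all $j\ge15$ and all abelian groups $A$.

We claim that $\operatorname{cat}T'\le2$. The argument compares Ganea fibrations, as in [DKR, §5]. The pullback of $G_2(Z)$ to $T'$ has a section, and $G_2(T')$ maps to this pullback. On fibres, this map is the threefold join of the 12-connected map $\Omega T'\to\Omega Z$, so it is at least 14-connected. The obstructions to lifting the section lie in cohomology groups of $T'$ in degrees at least 15. They vanish, which proves the claim.

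### Step 4. Doubling

**Lemma 7.2.** *For a compact connected manifold $V$ with nonempty boundary, $\operatorname{cat}DV\le\operatorname{cat}V+1$.*

*Proof.* This is the classical argument for the product inequality. Let $k=\operatorname{cat}V$, and let $U_0,\dots,U_k$ be the preimages of a categorical cover under the fold map $DV\to V$. Let $V_0,V_1$ be open collar neighbourhoods of the two halves. Each inclusion $V_j\to DV$ factors up to homotopy through the fold map. So every $U_i\cap V_j$ is null-homotopic in $DV$.

Choose partitions of unity $(\phi_i)$ and $(\psi_j)$ subordinate to the two covers. For nonempty sets $S\subset\{0,\dots,k\}$ and $S'\subset\{0,1\}$, let $O(S,S')$ be the open set where the products $\phi_i\psi_j$ indexed by $S\times S'$ are positive and larger than all the other products.

These sets cover $DV$, and each lies in some $U_i\cap V_j$. If two of them meet, their index sets $S\times S'$ are nested. So distinct sets with the same value of $|S|+|S'|$ are disjoint. This quantity takes $k+2$ values, and grouping by it gives a categorical cover with $k+2$ members. ∎

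Put $M=DT'$ and $N=DT$. These are smooth closed simply connected 27-manifolds. Doubling $T'\to T$ gives a map $M\to N$ of degree one.

Lemma 7.2 gives $\operatorname{cat}M\le3$ and $\operatorname{cat}N\le4$. Since $N^\circ$ retracts onto $T\simeq X$, Theorem B gives
$$\operatorname{Qcat}N=1+\operatorname{Qcat}N^\circ\ge1+\operatorname{Qcat}X=4 .$$
So $\operatorname{Qcat}N=\operatorname{cat}N=4$. Part (a) excludes $\operatorname{cat}M\le2$, and therefore $\operatorname{cat}M=3$. ∎

## References

[Ba] H. Bass, *Projective modules over free groups are free*, J. Algebra 1 (1964).

[BH] I. Berstein, P. Hilton, *Category and generalized Hopf invariants*, Illinois J. Math. 4 (1960).

[CLOT] O. Cornea, G. Lupton, J. Oprea, D. Tanré, *Lusternik–Schnirelmann Category*, AMS, 2003.

[DK] A. Dranishnikov, D. Kundu, *Rudyak's conjecture for lower dimensional 1-connected manifolds*, arXiv:2508.18534.

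[DKR] A. Dranishnikov, M. Katz, Yu. Rudyak, *Small values of the Lusternik–Schnirelmann category for manifolds*, Geom. Topol. 12 (2008); earlier version arXiv:0706.1625.

[DSa] A. Dranishnikov, R. Sadykov, *The Lusternik–Schnirelmann category of connected sum*, arXiv:1909.12976.

[DSc] A. Dranishnikov, J. Scott, *Surgery approach to Rudyak's conjecture*, arXiv:2008.06002.

[Ep] D. B. A. Epstein, *The degree of a map*, Proc. London Math. Soc. 16 (1966).

[GG] J. Gómez-Larrañaga, F. González-Acuña, *Lusternik–Schnirelmann category of 3-manifolds*, Topology 31 (1992).

[Hi] J. Hillman, *PD₄-complexes with free fundamental group*, Hiroshima Math. J. 34 (2004).

[ISS] N. Iwase, S. Saito, T. Sumi, *Homology of the universal covering of a co-H-space*, Trans. Amer. Math. Soc. 351 (1999).

[Iw] N. Iwase, *Lusternik–Schnirelmann category of a sphere-bundle over a sphere*, Topology 42 (2003).

[KW] J. Klein, B. Williams, *Homotopical intersection theory I*, Geom. Topol. 11 (2007).

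[Lu] J. Lurie, *Higher Algebra*, 2017.

[MS] J. P. May, J. Sigurdsson, *Parametrized Homotopy Theory*, AMS, 2006.

[Ru1] Yu. Rudyak, *On category weight and its applications*, Topology 38 (1999).

[Ru2] Yu. Rudyak, *Maps of degree 1 and Lusternik–Schnirelmann category*, arXiv:1605.07093.

[Si] W. Singhof, *Minimal coverings of manifolds with balls*, Manuscripta Math. 29 (1979).

[SST] H. Scheerer, D. Stanley, D. Tanré, *Fibrewise construction applied to Lusternik–Schnirelmann category*, Israel J. Math. 131 (2002).

[St] J. Stallings, *On torsion-free groups with infinitely many ends*, Ann. of Math. 88 (1968).

[Wa] C. T. C. Wall, *Surgery on Compact Manifolds*, 2nd ed., AMS, 1999.

[Wh] J. H. C. Whitehead, *A certain exact sequence*, Ann. of Math. 52 (1950).
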